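\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{constr}[thm]{Construction}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ev}{\mathrm{ev}}

\title{A Bertini Theorem for Point Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the members of an irreducible family of subvarieties that pass through general points of a smooth projective variety. Suppose they can pass through $N$ general points, where $N$ is large compared with the logarithm of their degree. If the members through two general points form an irreducible family, we prove the same is true for $N-2$ points. For Brill--Noether curves in $\PP^r$ we reach the sharp range: apart from finitely many degrees and genera for each $r$, the curves meeting general linear spaces form an irreducible family whenever this family has positive dimension. Our results also determine the Galois groups of most of the associated enumerative problems.
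\end{abstract}

\maketitle

\section{Introduction}\label{section: intro}

Passing through general points is among the most basic conditions one can impose on a family of subvarieties. Much work has gone into deciding when this condition can be met. For curves of general moduli in projective space, this is the interpolation problem, studied in \cite{Ata,ALY} and solved by Larson and Vogt \cite{LV}. Families through many general points of an arbitrary variety are studied in \cite{CLM}. This paper addresses the next question: do the solutions form an irreducible family? Bertini's theorem gives no answer, since a point has too large a codimension. We work over $\CC$ unless stated otherwise.

By a \textit{family} on a smooth projective variety $X$ we mean an irreducible variety $M$ together with a closed subscheme $U\subset M\times X$, flat over $M$, whose fibers are integral of positive dimension. We write $M(x_1,\dots,x_n)\subset M$ for the locus of members containing $x_1,\dots,x_n$. Our first result places no restriction on $X$, on the dimension of the members, or on their deformation theory.

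\begin{thm}\label{thm: bertini}
Let $X$ be a smooth projective variety of dimension $r$ with a very ample divisor $H$. Let $M$ be a family of subvarieties of $H$-degree $d$ that pass through $N\geq2$ general points, and set $\lambda=\log_2(d^r/H^r)$. Suppose $M(x_1,x_2)$ is irreducible for general $x_1,x_2$. Then $M(x_1,\dots,x_n)$ is irreducible for general $x_1,\dots,x_n$ in each of the following cases:
\begin{enumerate}[(1)]
\item $n\leq N-1-\lambda$;
\item $n\leq N-2$ and $N>\lambda^2+\lambda+4$.
\end{enumerate}
\end{thm}

The hypothesis on two points is necessary for the conclusion to hold for any $n\geq2$. It is automatic for the integral members of a component of the Hilbert scheme of $\PP^r$ (Lemma \ref{lem: few points}). The bound $N-2$ is within one of being optimal: $M(x_1,\dots,x_N)$ may be reducible of large dimension (Example \ref{ex: sharp}).

For curves of general moduli we can treat the last values of $n$ as well. Let $r\geq3$ and set
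\[
\rho(d,g)=(r+1)d-rg-r(r+1),\qquad \chi(d,g)=(r+1)d-(r-3)(g-1).
\]
When $\rho(d,g)\geq0$, a unique component of the Hilbert scheme of smooth nondegenerate curves of degree $d$ and genus $g$ in $\PP^r$ dominates $M_g$. It has dimension $\chi(d,g)$, and its members are called \textit{Brill--Noether curves}.

\begin{thm}\label{thm: BN}
Let $r\geq3$ and $\rho(d,g)\geq0$. Assume that one of the following holds:
\begin{enumerate}[(a)]
\item $\rho(d,g)>r$ and $(d,g,r)\notin\{(6,2,3),(7,4,3),(7,2,4),(8,2,5),(11,6,5)\}$;
\item $g\geq10r^2$.
\end{enumerate}
Let $\Lambda_1,\dots,\Lambda_m\subset\PP^r$ be general linear spaces of codimensions $a_i+1\geq2$. If $\sum a_i<\chi(d,g)$, then the Brill--Noether curves of degree $d$ and genus $g$ meeting every $\Lambda_i$ form an irreducible variety of dimension $\chi(d,g)-\sum a_i$.
\end{thm}

For each $r$, the hypotheses omit only finitely many pairs $(d,g)$. Some pairs must be omitted. Quintic space curves of genus $2$ through nine general points lie on the quadric through those points, and they form two surfaces, one for each of the bidegrees $(2,3)$ and $(3,2)$.

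When $\sum a_i=\chi(d,g)$ there are finitely many solutions. The permutations obtained by moving the $\Lambda_i$ form the \textit{Galois group} of the problem, in the sense of Harris \cite{Har}.

\begin{thm}\label{thm: galois}
Let $(d,g,r)$ be as in Theorem \ref{thm: BN}. If $\sum a_i=\chi(d,g)$ and $\sum\dim\Lambda_i\geq r-1$, then the Galois group is the full symmetric group.
\end{thm}

In $\PP^3$ this covers every such problem that involves a line. Irreducibility also lets us solve the interpolation problem without extending a finite ground field.

\begin{cor}\label{cor: finite fields}
Let $(d,g,r)$ be as in Theorem \ref{thm: BN} and let $(r-1)n<\chi(d,g)$. There is a constant $c$ such that, if $\mathbb{F}_q$ has characteristic greater than $c$, all but a proportion at most $c/q$ of the $n$-tuples in $\PP^r(\mathbb{F}_q)$ lie on a smooth, geometrically connected curve of degree $d$ and genus $g$ defined over $\mathbb{F}_q$.
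\end{cor}

Three questions are not settled here: the value $n=N-1$ in Theorem \ref{thm: bertini}, the finitely many pairs omitted from Theorem \ref{thm: BN}, and the Galois group when $\sum\dim\Lambda_i<r-1$.

The closest earlier results concern one or two points. Debarre proved a Bertini theorem for lines through a general point \cite[Th\'eor\`eme 6.1]{Deb}. Koll\'ar used irreducibility of the curves through two general points to compare their fundamental groups with that of $X$ \cite{Kol15}, and our Lemma \ref{lem: constant cover} uses the same principle. Lehmann and Tanimoto studied reducible families of rational curves through a point by means of the cover of $X$ given by Stein factorization \cite{LT}.

With more points the cover of $X$ is no longer fixed, since it moves with the points already imposed. We make use of this motion. A nontrivial cover must depend on every one of the points, so its degree at least doubles with each new point, and the symmetric group permutes many of its subcovers. A volume bound and a theorem on permutation groups \cite{GMP} then give Theorem \ref{thm: bertini}. For Theorem \ref{thm: BN} there are no points to spare. Instead we show that the branch divisor of the cover is a cone with vertex at each of the imposed points.

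\subsection{Outline}
Section \ref{section: preliminaries} recalls the results we use. In Section \ref{section: covers} we construct the covers and control their degrees. Section \ref{section: lines} proves a criterion for irreducibility in terms of curves that contain a line, and Section \ref{section: degenerations} verifies this criterion for Brill--Noether curves. The statements above are proved in Section \ref{section: proofs}.

\section{Preliminaries}\label{section: preliminaries}

Let $U\to M$ be a family on $X$. The $n$-fold fiber product $U_n$ of $U$ over $M$ is irreducible, and $M(x_1,\dots,x_n)$ is a fiber of the evaluation map $\ev_n\colon U_n\to X^n$. When $\ev_n$ is dominant, we let $k_n$ be the number of irreducible components of its general fiber. We set $k_0=1$.

\begin{lem}\label{lem: few points}
Let $M$ be a $\mathrm{PGL}_{r+1}$-equivariant family on $\PP^r$. If $n\leq r+1$ and $\ev_n$ is dominant, then $k_n=1$.
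\end{lem}

\begin{proof}
The group acts transitively on linearly independent $n$-tuples of points, with connected stabilizer. The stabilizer preserves each component of the fiber over such a tuple. Distinct components would therefore sweep out distinct components of $U_n$.
\end{proof}

\subsection{Covers and permutation groups}
A \textit{cover} of $X$ is a finite surjective morphism from a normal variety. By purity it is \'etale away from its branch divisor. Fundamental groups in characteristic zero do not change under extension of algebraically closed fields. Hence a cover of $X$ over an algebraically closed field $A\supset\CC$ is defined over $\CC$ as soon as its branch divisor is \cite[Expos\'es X and XIII]{SGA}.

The next lemma is a classical argument going back to Fano; see \cite[Section V.2]{Kol96}.

\begin{lem}\label{lem: volume}
Let $L$ be an ample Cartier divisor on a projective variety $Y$ of dimension $r$. If two general points of $Y$ lie on an integral curve of $L$-degree $d$, then $L^r\leq d^r$.
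\end{lem}

\begin{proof}
Let $0<\epsilon<(L^r)^{1/r}$ and let $y\in Y$ be general. For $m\gg0$ some $D\in|mL|$ has multiplicity at least $m\epsilon$ at $y$. A curve $C$ joining $y$ to a general point is not contained in $D$, so $md=D\cdot C\geq m\epsilon$.
\end{proof}

\begin{thm}[Guralnick--Mar\'oti--Pyber \cite{GMP}]\label{thm: GMP}
Let $G\trianglelefteq G'\leq S_\kappa$ be transitive permutation groups. The product of the orders of the nonabelian composition factors of $G'/G$ is at most $\kappa^{\log_2\kappa}$.
\end{thm}

This theorem relies on the classification of finite simple groups. We use it only for Theorem \ref{thm: bertini}(2).

\subsection{Interpolation}

\begin{defn}
A vector bundle $E$ on a smooth connected curve \textit{satisfies interpolation} if there are effective divisors $D_-$ and $D_+$ with $\deg D_+=\deg D_-+1$ and
\[
H^1(E(-D_-))=0=H^0(E(-D_+)).
\]
\end{defn}

This condition is open in families. It is equivalent to requiring that $H^1(E)=0$ and that $h^0(E(-D))=\max(0,\chi(E(-D)))$ for a general effective divisor $D$ of each degree.

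For a point $u$ and a subspace $\Lambda\subset E|_u$, write $E[u\to\Lambda]$ for the kernel of $E\to E|_u/\Lambda$. We include a proof of the following standard fact (compare \cite{Ata,ALY}).

\begin{lem}\label{lem: modification}
Suppose $E$ satisfies interpolation. Let $u$ be general, let $\Lambda\subset E|_u$ be a general subspace of codimension $a$, and set $E'=E[u\to\Lambda]$. Then $E'(u)$ satisfies interpolation. If $a\leq\chi(E)$, so does $E'$.
\end{lem}

\begin{proof}
Write $\chi(E)=n\operatorname{rk}E+c$ with $0\leq c<\operatorname{rk}E$, and let $D_j$ be a general effective divisor of degree $j$. The space $H^0(E(-D_n))$ maps isomorphically to a $c$-dimensional subspace $W\subset E|_u$.

If $a\leq c$, then $W$ surjects onto $E|_u/\Lambda$, so $H^1(E'(-D_n))=0$. Since $H^0(E'(-D_{n+1}))=0$, both claims follow.

If $a>c$, then $W\cap\Lambda=0$, so $H^0(E'(-D_n))=0$. The inclusion $E(-u)\subset E'$ gives $H^1(E'(u-D_n))=0$, which proves the first claim. If moreover $a\leq\chi(E)$, then $n\geq1$, and the same inclusion gives $H^1(E'(-D_{n-1}))=0$.
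\end{proof}

Our degenerate curves will be unramified stable maps $C\to\PP^r$. We call such a map a Brill--Noether curve if it lies in the closure of the smooth Brill--Noether curves. Write $T=T_{\PP^r}$ and let $N_C$ be the normal bundle of the map. We use three standard facts.
\begin{itemize}
\item We have $\chi(N_C)=\chi(d,g)$. If $H^1(N_C)=0$, then the space of stable maps is smooth at $C$ with tangent space $H^0(N_C)$.
\item If $H^1(T|_C)=0$, then $H^1(N_C)=0$ and the map extends to every deformation of its domain. If the map is also nondegenerate, it is therefore a Brill--Noether curve.
\item If $C=C_1\cup_\Gamma C_2$, then $N_C|_{C_1}(-\Gamma)$ is obtained from $N_{C_1}$ by the modifications $[u\to T_uC_2]$ for $u\in\Gamma$. The quotient $N_C|_{C_1}/N_{C_1}$ is the space of first-order smoothings of the nodes $\Gamma$ \cite{HH}.
\end{itemize}

\begin{thm}[\cite{Lar16,LV}]\label{thm: LV}
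Let $C\subset\PP^r$ be a general Brill--Noether curve of degree $d$ and genus $g$.
\begin{enumerate}[(1)]
\item $T|_C$ satisfies interpolation.
\item $N_C$ satisfies interpolation unless
\[
(d,g,r)\in\{(5,2,3),(6,4,3),(6,2,4),(7,2,5),(10,6,5)\}.
\]
\end{enumerate}
\end{thm}

\begin{lem}\label{lem: linear spaces}
Consider a component of the space of stable maps to $\PP^r$ whose general member is an unramified map from a smooth curve $C$ with $N_C$ satisfying interpolation. Fix integers $1\leq a_i\leq r-1$ with $\sum a_i\leq\chi(N_C)$. Let $\mathcal{I}$ be the irreducible variety of tuples $(C,(u_i),(\Lambda_i))$, where $C$ is smooth, $u_i\in C$, and $\Lambda_i$ is a linear space of codimension $a_i+1$ through the image of $u_i$.

Then $\mathcal{I}$ dominates the product of Grassmannians. At a general point of $\mathcal{I}$ the fiber has tangent space $H^0(N')$, where $N'\subset N_C$ has colength $\sum a_i$ and satisfies interpolation.
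\end{lem}

\begin{proof}
At a general point, $\Lambda_i$ determines a general subspace $\overline{\Lambda}_i\subset N_C|_{u_i}$ of codimension $a_i$. Let $N'$ be the result of the modifications $[u_i\to\overline{\Lambda}_i]$. It satisfies interpolation by Lemma \ref{lem: modification}. Thus $H^0(N_C)\to\bigoplus N_C|_{u_i}/\overline{\Lambda}_i$ is surjective with kernel $H^0(N')$. The differential of the projection to the Grassmannians is therefore surjective with the same kernel.
\end{proof}

\section{Covers Defined by Point Conditions}\label{section: covers}

In this section, we attach a cover of $X$ to each set of point conditions and study its degree. Let $U\to M$ be a family on $X$ such that $\ev_N$ is dominant, with $N\geq2$.

\begin{constr}\label{constr: covers}
Let $\Omega$ be an algebraic closure of $\CC(U_N)$, and let $(c,x_1,\dots,x_{N-1},y)\in U_N(\Omega)$ be the generic point. Thus $x_1,\dots,x_{N-1},y$ are independent generic points of $X$. For $I\subset\{1,\dots,N-1\}$, define subfields of $\Omega$ by
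\[
A_I=\overline{\CC(x_i:i\in I)},\qquad L_I=\text{the algebraic closure of $A_I(y)$ in $A_I(c,y)$}.
\]
Let $V_I$ be the locus of $c$ over $A_I$. It is a component of the geometric generic fiber of $\ev_{|I|}$, and the other components are its Galois conjugates. The function field of $U|_{V_I}$ is $A_I(c,y)$, and that of $X_{A_I}$ is $A_I(y)$. Hence evaluation factors as
\[
U|_{V_I}\dashrightarrow Y_I\longrightarrow X_{A_I},
\]
where $Y_I$ is the cover with function field $L_I$ and the first map has irreducible general fiber. Let $B_I$ be the branch divisor of $Y_I$.

Any permutation $\sigma$ of $x_1,\dots,x_{N-1}$ extends to an automorphism of $\Omega$ over $\CC(c,y)$. This automorphism carries $A_I,L_I,B_I$ to $A_{\sigma I},L_{\sigma I},B_{\sigma I}$. In particular the degree of $Y_I$ depends only on $j=|I|$. We denote it by $\kappa_j$.
\end{constr}

\begin{lem}\label{lem: tower}
We have $k_{j+1}=k_j\kappa_j$. For $I\subset J$, the subfield $A_JL_I\subset L_J$ is the function field of the base change of $Y_I$ to $A_J$. In particular, $\kappa_j$ divides $\kappa_{j+1}$.
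\end{lem}

\begin{proof}
The geometric generic fiber of $\ev_j$ has $k_j$ conjugate components, and imposing $y$ on any one of them gives $\kappa_j$ components. For the second claim, $A_J$ and $L_I$ are algebraically independent over the algebraically closed field $A_I$. They are therefore linearly disjoint over $A_I$.
\end{proof}

For the rest of this section we assume $k_2=1$. We first show that a nontrivial cover depends on each of the points that define it.

\begin{lem}\label{lem: constant cover}
If $B_I$ is defined over $A_{I\setminus\{i\}}$ for some $i\in I$, then $\kappa_{|I|}=1$.
\end{lem}

\begin{proof}
Permutations of $I$ preserve $B_I$, so the hypothesis holds for every $i\in I$. Since the $x_i$ are independent, $\bigcap_{i\in I}A_{I\setminus\{i\}}=\CC$. Thus the Chow point of $B_I$ is defined over $\CC$, and $Y_I$ is the base change of a cover $Y\to X$ over $\CC$. By Construction \ref{constr: covers}, this cover has a rational section over the geometric generic member $Z$ of $M$.

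Suppose $\deg Y>1$. Let $\widetilde{X}\to X^\circ$ be the Galois closure of $Y$ over a dense open set where $Y$ is \'etale. Since $Y$ has a rational section over $Z$, the preimage of $Z$ in $\widetilde{X}$ has irreducible components $Z_1,\dots,Z_b$ with $b\geq2$. As $k_2=1$, the field $\CC(X^2)$ is algebraically closed in $\CC(U_2)$. It follows that $U_2\times_{X^2}\widetilde{X}^2$ is irreducible. The absolute Galois group of $\CC(M)$ must then act transitively on the components $Z_i\times Z_j$ of its geometric generic fiber over $M$. However, this group preserves the components with $i=j$, a contradiction.
\end{proof}

\begin{cor}\label{cor: doubling}
If $j\leq N-2$ and $\kappa_j>1$, then $\kappa_{j+1}\geq2\kappa_j$.
\end{cor}

\begin{proof}
Otherwise $\kappa_{j+1}=\kappa_j$ by Lemma \ref{lem: tower}. Choose $I\subset J$ of sizes $j$ and $j+1$. Then $L_J=A_JL_I$, so $B_J$ is defined over $A_I$. Lemma \ref{lem: constant cover} gives $\kappa_{j+1}=1$, a contradiction.
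\end{proof}

This growth is limited as long as two point conditions remain available. Let $H$, $d$ and $\lambda$ be as in Theorem \ref{thm: bertini}.

\begin{lem}\label{lem: degree bound}
If $j\leq N-2$, then $\kappa_j\leq2^\lambda$.
\end{lem}

\begin{proof}
Let $I=\{1,\dots,j\}$. The pair $(x_{N-1},y)$ is generic in $X^2$ over $A_I$, so pairs of points on members of $V_I$ dominate $X^2$. Their images dominate $Y_I^2$, because $Y_I^2$ is irreducible and finite over $X^2$. Two general points of a member lie on a general linear section of dimension one, which is an integral curve of $H$-degree $d$. This curve lifts birationally to $Y_I$. Applying Lemma \ref{lem: volume} to the pullback of $H$ gives $\kappa_jH^r\leq d^r$.
\end{proof}

The first step of the growth is much larger than Corollary \ref{cor: doubling} predicts.

\begin{prop}\label{prop: jump}
Let $5\leq m\leq N-1$. If $\kappa_{m-1}>1$, then $(\log_2\kappa_m)^2\geq\log_2(m!/2)\geq m$.
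\end{prop}

\begin{proof}
Set $J=\{1,\dots,m\}$ and $K=A_J(y)$. For $i\in J$, consider the intermediate field $F_i=A_JL_{J\setminus\{i\}}$ of $L_J/K$. These $m$ fields are distinct. Indeed, if $F_i=F_j$ with $i\neq j$, then $B_{J\setminus\{i\}}=B_{J\setminus\{j\}}$ is defined over $A_{J\setminus\{i\}}\cap A_{J\setminus\{j\}}=A_{J\setminus\{i,j\}}$. This contradicts Lemma \ref{lem: constant cover}.

Let $\widehat{L}\subset\Omega$ be the Galois closure of $L_J/K$, and let $S$ be the set of $K$-embeddings $L_J\to\widehat{L}$. The set $S$ has $\kappa_m$ elements, and $G=\operatorname{Gal}(\widehat{L}/K)$ acts on it faithfully and transitively. Restriction of embeddings to $F_i$ defines a $G$-invariant partition $\Pi_i$ of $S$. By Galois theory, $\Pi_1,\dots,\Pi_m$ are distinct.

Let $\sigma$ be a permutation of $J$, extended to $\Omega$ as in Construction \ref{constr: covers}. It preserves $K$, $L_J$ and $\widehat{L}$, so it acts on $S$ by $\iota\mapsto\sigma\iota\sigma^{-1}$. This permutation normalizes $G$ and carries $\Pi_i$ to $\Pi_{\sigma(i)}$. Let $G'\leq\operatorname{Sym}(S)$ be generated by $G$ and all such permutations. Then $G\trianglelefteq G'$, and the action on the partitions gives a surjection $G'/G\to S_m$. Hence the alternating group of degree $m$ is a composition factor of $G'/G$. The claim follows from Theorem \ref{thm: GMP}.
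\end{proof}

\begin{exmp}\label{ex: sharp}
Fix a line $\ell_0\subset\PP^3$ and an integer $m\geq2$. Let $M$ be the family of smooth complete intersections of type $(m,m+2)$ that meet $\ell_0$. Then $k_2=1$, since both equations vary in linear spaces once a point of $\ell_0$ is chosen.

Let $N=\binom{m+3}{3}-1$. Then $N$ general points lie on a unique surface of degree $m$, which meets $\ell_0$ in $m$ points. Each of these gives a positive-dimensional component of $M(x_1,\dots,x_N)$, so $k_N=m$. Here $\lambda=3\log_2(m^2+2m)$, so Theorem \ref{thm: bertini}(2) applies for large $m$.
\end{exmp}

\section{Curves Containing a Line}\label{section: lines}

In this section, we prove a criterion for irreducibility that needs no spare points.

\begin{prop}\label{prop: line criterion}
Let $M$ be a $\mathrm{PGL}_{r+1}$-invariant irreducible locally closed subvariety of the Hilbert scheme of $\PP^r$ parameterizing integral curves, and let $n\geq2$. Suppose that for general $x_1,\dots,x_n$, the closure $\overline{M}$ contains a curve through $x_1,\dots,x_n$ that has the line $\overline{x_1x_n}$ as a component of multiplicity one. Then $k_n=1$.
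\end{prop}

We begin with an observation about covers of projective space. It holds over any algebraically closed field of characteristic zero.

\begin{lem}\label{lem: cone}
Let $Y\to\PP^r$ be a cover and let $x\in\PP^r$. If $Y$ has a rational section over each line in a dense set of lines through $x$, then its branch divisor is empty or a cone with vertex $x$.
\end{lem}

\begin{proof}
Compose the cover with projection from $x$. Since $Y$ is irreducible, the components of the geometric generic fiber of $Y\dashrightarrow\PP^{r-1}$ are conjugate. Thus for a general line $\ell$ through $x$, all components of the preimage of $\ell\setminus\{x\}$ have the same degree over $\ell$. By hypothesis this degree is one.

Suppose some component $B$ of the branch divisor is not a cone with vertex $x$. Then $\ell$ meets $B$ transversely at a general point of $B$. Above this point, the preimage of $\ell$ has a branch of the form $t\mapsto t^e$ with $e\geq2$. This branch lies on a component of degree at least two, a contradiction.
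\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: line criterion}]
The fiber powers of the universal curve over $\overline{M}$ are flat over $\overline{M}$ with irreducible generic fiber, so they are irreducible. In particular $\ev_n$ is dominant. By Lemma \ref{lem: few points} we may assume $n\geq r+2$.

Apply Construction \ref{constr: covers} with $N=n$ and $I=\{1,\dots,n-1\}$, and work over $A_I$. The locus of curves in $\overline{M}$ through $x_1,\dots,x_{n-1}$ is the union of the Galois conjugates of $\overline{V}_I$. For a general line $\ell$ through $x_1$, this locus contains a curve $C_\ell$ having $\ell$ as a component of multiplicity one. After conjugating, we may assume $C_\ell\in\overline{V}_I$ for a dense set of such lines.

Fix one of these lines. Choose a map from a smooth curve to $\overline{V}_I$ whose image contains $C_\ell$ and a general point. Let $\mathcal{C}$ be the pullback of the universal curve. It is an integral surface with a rational map to $Y_I$ over $\PP^r$. The special fiber is reduced at the generic point of $\ell$, so $\mathcal{C}$ is regular there and the rational map extends over that point. Thus $Y_I$ has a rational section over $\ell$.

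By Lemma \ref{lem: cone}, $B_I$ is empty or a cone with vertex $x_1$. Permutations of $I$ preserve $B_I$, so the same holds with any $x_i$, $i\in I$, in place of $x_1$. These points span $\PP^r$. Hence every partial derivative of the equation of $B_I$ vanishes, and $B_I$ is empty. Since $\PP^r$ is simply connected, $\kappa_{n-1}=1$. Lemma \ref{lem: tower} now gives $k_n=1$.
\end{proof}

\section{Degenerations of Brill--Noether Curves}\label{section: degenerations}

In this section, we construct the curves required by Proposition \ref{prop: line criterion}. We write $C'\cup\ell$ for a stable map obtained by attaching to $C'$, at a single point, a line not tangent to $C'$ there.

\begin{prop}\label{prop: tail}
Let $(d,g,r)$ be as in Theorem \ref{thm: BN}. There is a component of the space of stable maps of degree $d-1$ and genus $g$ whose general member $C'$ has the following properties:
\begin{enumerate}[(1)]
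\item $C'$ is a nondegenerate unramified map from a smooth curve, and $N_{C'}$ satisfies interpolation;
\item a general union $C'\cup\ell$ is a Brill--Noether curve.
\end{enumerate}
\end{prop}

When $\rho(d,g)\leq r$ we have $\rho(d-1,g)<0$, so Theorem \ref{thm: LV} does not apply to $C'$. We build $C'$ by gluing two Brill--Noether curves at general points, a construction studied in \cite{Lar22}. To control the normal bundle we need the tangent lines at the nodes to be general as well. The next two lemmas arrange this.

\begin{lem}\label{lem: two RNC}
Let $R$ and $R'$ be general rational normal curves through a set $\Gamma$ of $r+2$ general points of $\PP^r$, and let $p\in R\setminus\Gamma$. Then $R\cup_\Gamma R'$ is unramified, and $H^1(N_{R\cup R'}|_R(-\Gamma-2p))=0$.
\end{lem}

\begin{proof}
Parameterize $R$ by $\nu(z)=(1,z,\dots,z^r)$, and let $\Gamma$ correspond to $z_1,\dots,z_{r+2}$. Choose nonzero constants $c_j$ such that the vectors $v_j=c_j\nu(z_j)$ sum to zero. For distinct $b_1,\dots,b_{r+2}$, the map $t\mapsto\sum_jv_j/(t-b_j)$ parameterizes a rational normal curve $R'$ through $\Gamma$. Its tangent line at $v_i$ is spanned by $v_i$ and
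\[
w_i=\sum_{j\neq i}\frac{v_j}{b_i-b_j}.
\]
If $b_j=\epsilon^{-j}$ and $\epsilon\to0$, then $b_iw_i$ tends to $v_1+\dots+v_{i-1}$. In particular the tangent line at $v_2$ tends to the chord through $v_1$. Since the points may be reordered, a general $R'$ is tangent to $R$ at no point of $\Gamma$.

Hyperplanes tangent to $R$ at $\nu(z_0)$ correspond to polynomials $(z-z_0)^2q(z)$ with $\deg q\leq r-2$. This identifies $N_R$ with $Q^\vee\otimes\OO_{\PP^1}(r+2)$, where $Q$ is the space of such $q$. Under this identification the limit of $b_iw_i$ is the functional
\[
q\longmapsto\sum_{j<i}c_j(z_j-z_i)^2q(z_j).
\]
If all these functionals vanish on $q$, then $q(z_1)=\dots=q(z_{r+1})=0$ by induction, so $q=0$. Thus for general $R'$ the directions $w_i$ span $Q^\vee$.

Choose $r-1$ of them forming a basis. The corresponding modifications of the bundle $N_R(-\Gamma-2p)\cong Q^\vee\otimes\OO_{\PP^1}(-2)$ show that $N_{R\cup R'}|_R(-\Gamma-2p)$ contains $\OO_{\PP^1}(-1)^{\oplus(r-1)}$ with finite cokernel. This proves the vanishing.
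\end{proof}

\begin{lem}\label{lem: tangents}
Let $C$ be a general Brill--Noether curve of genus $g\geq(s+1)(r+1)$, and let $\Gamma\subset C$ be a set of $s$ general points. Then $H^1(N_C(-2\Gamma))=0$. Consequently such curves pass through $s$ general points with general tangent lines.
\end{lem}

\begin{proof}
Let $d=\deg C$. Subtracting $(r,r+1)$ from $(d,g)$ does not change $\rho$, so we may take a general Brill--Noether curve $B$ of degree $d-(s+1)r$ and genus $g-(s+1)(r+1)$. Attach a general rational normal curve $R_0$ to $B$ at $r+2$ general points. For $1\leq i\leq s$, attach a general rational normal curve $R_i$ to $R_0$ along a set $\Gamma_i$ of $r+2$ general points. The result $C_0$ has degree $d$ and genus $g$. It is unramified, since the proof of Lemma \ref{lem: two RNC} shows that the tangent line of each attached curve at each of its nodes can be varied.

We have $T|_{R_i}\cong\OO_{\PP^1}(r+1)^{\oplus r}$, which has no $H^1$ after twisting down by $r+2$ points. Since $H^1(T|_B)=0$, it follows that $T$ has no $H^1$ on $B\cup R_0$ or on $C_0$. Hence $C_0$ is a Brill--Noether curve and $H^1(N_{B\cup R_0})=0$.

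Choose general points $p_i\in R_i$ for $1\leq i\leq s$, and consider the sequence
\[
0\to\bigoplus_{i=1}^sN_{C_0}|_{R_i}(-\Gamma_i-2p_i)\to N_{C_0}(-2p_1-\dots-2p_s)\to N_{C_0}|_{B\cup R_0}\to0.
\]
The first term has no $H^1$ by Lemma \ref{lem: two RNC}. The last has none because it contains $N_{B\cup R_0}$ with finite cokernel. The lemma follows by semicontinuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: tail}]
First suppose (a) holds. Then $\rho(d-1,g)\geq0$, and we take $C'$ to be a general Brill--Noether curve. Property (1) is Theorem \ref{thm: LV}(2). Property (2) holds because $H^1(T|_{C'\cup\ell})=0$.

Suppose instead that (b) holds. Write $\rho=\rho(d,g)$, set $s=4(r-1)$ and $t=5(r-1)$, and define
\[
(d_2,g_2)=\big(r(t+1),(r+1)t\big),\qquad (d_1,g_1)=(d-1-d_2,\ g-g_2-s+1).
\]
Direct computation gives
\[
\rho(d_2,g_2)=0,\qquad \rho(d_1,g_1)=\rho+r(s-r-3)-1>0.
\]
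Both $g_1$ and $g_2$ are at least $(s+1)(r+1)$. For $g_1$ this amounts to $g\geq9r^2+5r-13$, which follows from (b).

By Lemma \ref{lem: tangents}, we may choose general Brill--Noether curves $C_i$ of degree $d_i$ and genus $g_i$ through a common set $\Gamma$ of $s$ general points, with independent general tangent lines. Thus $(C_1,\Gamma)$ is a general pointed curve, the tangent lines of $C_2$ are general relative to it, and the same is true with the indices exchanged. The curve $C_0=C_1\cup_\Gamma C_2$ has degree $d-1$ and genus $g$.

We first show that $C_0$ deforms to a curve satisfying (1). Consider the sequence
\[
0\to N_{C_0}|_{C_1}(-\Gamma)\to N_{C_0}\to N_{C_0}|_{C_2}\to0.
\]
Both outer terms satisfy interpolation by Theorem \ref{thm: LV}(2) and Lemma \ref{lem: modification}. For the first term we need $\chi(N_{C_1})\geq s(r-2)$, which follows from Lemma \ref{lem: tangents}. The Euler characteristic of the last term is
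\[
\chi(d_2,g_2)+s=3(r+1)t+(r-1)(r+3)+s,
\]
a multiple of its rank $r-1$. Hence $N_{C_0}|_{C_2}(-D)$ has no cohomology for a general effective divisor $D$ of suitable degree. Let $D_-$ and $D_+$ be general divisors on $C_1$ exhibiting interpolation for the first term. Then
\[
H^1(N_{C_0}(-D-D_-))=0=H^0(N_{C_0}(-D-D_+)).
\]
In particular $C_0$ is unobstructed. The space $H^0(N_{C_0})$ surjects onto $H^0(N_{C_0}|_{C_2})$, which in turn surjects onto the first-order smoothings of the nodes because $H^1(N_{C_2})=0$. A general deformation $C'$ of $C_0$ therefore has smooth domain, and it satisfies (1) by semicontinuity.

It remains to prove (2). Attach a general line $\ell$ to $C_1$. Then $C_1\cup\ell$ deforms to a general Brill--Noether curve $C_1^+$ of degree $d_1+1$ and genus $g_1$, and we may deform $\Gamma$ to a general subset of $C_1^+$. Since $H^1(N_{C_2}(-\Gamma))=0$, the curve $C_2$ can be deformed along with $\Gamma$. Now
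\[
\chi(T|_{C_1^+})=(r+1)(d_1+1)-r(g_1-1)=\rho+rs\geq rs.
\]
Theorem \ref{thm: LV}(1) gives $H^1(T|_{C_1^+}(-\Gamma))=0$ and $H^1(T|_{C_2})=0$. Thus $T$ has no $H^1$ on $C_1^+\cup_\Gamma C_2$. This union is therefore a Brill--Noether curve, and so is its specialization $C_0\cup\ell$.

Finally, $H^1(N_{C_0})=0$ implies $H^1(N_{C_0\cup\ell})=0$, so $C_0\cup\ell$ lies on only one component of the space of stable maps. Its deformations $C'\cup\ell$ are therefore Brill--Noether curves.
\end{proof}

\begin{cor}\label{cor: points}
Let $(d,g,r)$ be as in Theorem \ref{thm: BN}. If $(r-1)n<\chi(d,g)$, then the family $M$ of smooth Brill--Noether curves has $k_n=1$.
\end{cor}

\begin{proof}
By Lemma \ref{lem: few points} we may assume $n\geq2$. Let $C'$ be as in Proposition \ref{prop: tail}. We have
\[
\chi(N_{C'})=\chi(d,g)-(r+1)\geq(r-1)(n-2)+(r-2).
\]
By Lemma \ref{lem: linear spaces}, for general $x_1,\dots,x_n$ we may take $C'$ to pass through $x_2,\dots,x_{n-1}$ and to meet $\ell=\overline{x_1x_n}$. Moreover, we may take $C'\cup\ell$ to be general among such unions, so it is a limit of members of $M$. The corresponding flat limit in the Hilbert scheme has the same underlying cycle. It passes through every $x_i$ and contains $\ell$ with multiplicity one. Proposition \ref{prop: line criterion} applies.
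\end{proof}

\section{Proof of Main Theorems}\label{section: proofs}

\begin{proof}[Proof of Theorem \ref{thm: bertini}]
By Lemma \ref{lem: tower}, we may assume $\kappa_j>1$ for some $j\leq N-1$. Take $j$ minimal, so that $k_n=1$ for all $n\leq j$. If $j\leq N-2$, then Corollary \ref{cor: doubling} and Lemma \ref{lem: degree bound} give
\[
2^{N-1-j}\leq\kappa_{N-2}\leq2^\lambda.
\]
Hence $j\geq N-1-\lambda$. This also holds if $j=N-1$, since $\lambda\geq0$ by Lemma \ref{lem: degree bound}. This proves (1).

For (2), suppose $j\leq N-3$ and set $m=j+1$. Then $m\geq N-\lambda>\lambda^2+4$, so $m\geq5$. As $m\leq N-2$, Proposition \ref{prop: jump} and Lemma \ref{lem: degree bound} give $m\leq(\log_2\kappa_m)^2\leq\lambda^2$. This is a contradiction, so $j\geq N-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: BN}]
Let $M$ be the family of smooth Brill--Noether curves. The five exceptions in Theorem \ref{thm: LV}(2) have $\rho\leq2$ and $g\leq6$, so Lemma \ref{lem: linear spaces} applies to $M$. Order the linear spaces so that $\Lambda_1,\dots,\Lambda_n$ are points and the others have positive dimension. Set
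\[
W_i=\{(C,u_1,\dots,u_i)\mid C\in M,\ u_j\in C\cap\Lambda_j\text{ for }j\leq i\}.
\]
By Lemma \ref{lem: linear spaces}, $W_i$ has pure dimension $\chi(d,g)-a_1-\dots-a_i$. By Corollary \ref{cor: points}, $W_n$ is irreducible.

Suppose $W_i$ is irreducible for some $n\leq i<m$. The universal curve over $W_i$ is then irreducible. The tangent space to $W_i$ at a general point is the space of sections of a bundle satisfying interpolation, so the image of this universal curve in $\PP^r$ has dimension $1+\min(\dim W_i,r-1)$. We have $\dim W_i>a_{i+1}$ by hypothesis, and $r-1>a_{i+1}$ because $\Lambda_{i+1}$ is not a point. Thus the dimension of the image exceeds the codimension of $\Lambda_{i+1}$. By Bertini's theorem \cite[Th\'eor\`eme 6.10]{Jou}, the preimage $W_{i+1}$ of $\Lambda_{i+1}$ is irreducible.

By induction $W_m$ is irreducible. It maps generically finitely onto the locus in the statement.
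\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: galois}]
We may assume $\dim\Lambda_m>0$. By the preceding proof, $W_{m-1}$ is irreducible of dimension $a_m$, and its curves sweep out an irreducible variety $\Sigma$ of dimension $a_m+1=\operatorname{codim}\Lambda_m$. As $\Lambda_m$ varies, the monodromy on $\Sigma\cap\Lambda_m$ is the full symmetric group, by the uniform position theorem \cite[Chapter III, \S1]{ACGH}. It therefore suffices to show that the universal curve over $W_{m-1}$ maps birationally to $\Sigma$.

Take a general point $(C,u_1,\dots,u_m)\in U_m$ and general linear spaces $\Lambda_i\ni u_i$. Then $C\cap\Lambda_i=\{u_i\}$. Suppose $C^*\in M$ passes through $u_m$ and meets every $\Lambda_i$. We must show that $C^*=C$. Let $J=\{i\mid u_i\notin C^*\}$, so that $m\notin J$.

The tuple $(u_i)_{i\notin J}$ is a general point of the image of $\ev_{m-|J|}$. Since $U_{m-|J|}$ is irreducible and $N_C$ satisfies interpolation, the curves through these points form a locus of pure dimension
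\[
\delta=\max\big(0,\ \chi(d,g)-(r-1)(m-|J|)\big)=\max\Big(0,\ \sum_{i\in J}a_i-\sum_{i\notin J}\dim\Lambda_i\Big).
\]
Among linear spaces $\Lambda_i\ni u_i$, meeting a given curve that misses $u_i$ is a condition of codimension at least $a_i$. Generality of the $\Lambda_i$ thus requires $\delta\geq\sum_{i\in J}a_i$. Since $\dim\Lambda_m>0$, this forces $J=\emptyset$.

Finally, the hypothesis $\sum\dim\Lambda_i\geq r-1$ says that $(r-1)(m-1)\geq\chi(d,g)$. So only finitely many members of $M$ contain $u_1,\dots,u_{m-1}$. The general point $u_m\in C$ lies on none of them other than $C$, and $C^*=C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: finite fields}]
The family $M$ is defined over $\mathbb{Q}$, since it is the unique component of nondegenerate curves dominating $M_g$. By Corollary \ref{cor: points}, the generic fiber of $\ev_n$ is geometrically irreducible. After inverting finitely many primes, $M$ extends to a family of smooth geometrically connected curves over an open subset of $\operatorname{Spec}\mathbb{Z}$, and $\ev_n$ has nonempty geometrically irreducible fibers outside a relative hypersurface. This hypersurface has $O(q^{rn-1})$ points over $\mathbb{F}_q$. By the Lang--Weil estimate, the fiber over every other $\mathbb{F}_q$-point has a rational point once $q$ is large.
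\end{proof}

\end{document}
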